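\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rh}{\widehat{\RR}}
\newcommand{\Hb}{\overline{\HH}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\eqd}{\stackrel{d}{=}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Smooth Density of States and Localization\\[1mm]
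for Singular Potentials on the Bethe Lattice}

\vspace{4ex}
{\sl ABSTRACT}
\end{center}

\begin{small}
Consider the Anderson model on the regular tree of degree $K+1\ge3$. We prove that its density of states is $C^\infty$ on the whole real line whenever the single-site law has finite moments of all orders and is not a point mass. A finite first moment suffices for a locally bounded density. The single-site law needs no regularity, so Bernoulli potentials of every amplitude are covered; for $K=1$ the statement is false. We deduce Anderson localization at the bottom of the spectrum under an explicit condition that Bernoulli potentials can satisfy. The proof has features in common with the method by which Fill and Janson found the fixed points of the {\tt Quicksort} transformation.

\smallskip\noindent
{\em AMS\/} 2020 {\em subject classifications.} Primary 82B44; secondary 47B80, 60E10, 60H25.

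\smallskip\noindent
{\em Key words and phrases.} Anderson--Bernoulli model, Bethe lattice, density of states, localization, fixed point, Cauchy distribution, characteristic function.

\smallskip\noindent
\end{small}

\section{Introduction, background, and outline}

Fix an integer $K\ge2$, and let $o$ be a vertex of the Bethe lattice, the infinite tree in which every vertex has $K+1$ neighbors. The Anderson model on this tree is the self-adjoint operator
$$
(Hf)(x)=\sum_{y\sim x}f(y)+V_xf(x)
$$
on $\ell^2$, where the $V_x$ are independent copies of a real random variable $V$. We assume throughout that {\em $V$ is not almost surely constant and $\EE|V|<\infty$}. Write $G(x,y;z)$ for the entries of $(H-z)^{-1}$. The {\em density of states\/} is the probability measure $\Nc$ determined by
$$
\int\frac{\Nc(d\lambda)}{\lambda-z}=\EE\,G(o,o;z),\qquad \Im z>0.
$$

If $V$ has a bounded density, then so does $\Nc$ \cite{Wegner}. The proof averages over a single $V_x$, as do the proofs of localization on trees \cite{AM,AWbook}, and this averaging fails when $V$ has atoms. The failure is real on the line ($K=1$), where a Bernoulli potential of large amplitude gives $\Nc$ a singular part \cite{CKM}. Our main result is that this cannot happen once the tree branches.

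\begin{theorem}\label{T:main}
{\rm(a)} The measure $\Nc$ has a locally bounded density.

{\rm(b)} If all moments of $V$ are finite, then this density belongs to $C^\infty(\RR)$.
\end{theorem}

The estimates behind this theorem can also replace averaging in a proof of localization. If the minimum of the support of $V$ is $0$, then almost surely the spectrum of $H$ begins at $E_0:=-2\sqrt K$ and contains $[E_0,-E_0]$ \cite{AWbook}.

\begin{theorem}\label{T:loc}
Suppose that all moments of $V$ are finite, that the minimum of its support is $0$, and that
\begin{equation}\label{cond}
\EE\,\frac{K}{V+\sqrt K}<1.
\end{equation}
Then there are $\epsilon,c>0$ such that, almost surely, the spectrum of $H$ in $[E_0,E_0+\epsilon]$ is pure point, with a complete set of eigenfunctions $f$ satisfying $\sum_xe^{c\,{\rm dist}(o,x)}|f(x)|^2<\infty$.
\end{theorem}

\begin{corollary}
Let $\PP(V=0)=p=1-\PP(V=\lambda)$. Localization holds near $E_0$ if $0<p<K^{-1/2}$ and $\lambda$ is large. For $K=2$ and $p=1/2$ it holds for every $\lambda>2$. \qed
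\end{corollary}

Two lines of earlier work bear on these results. The first is the spectral theory of $H$, which goes back to \cite{AAT}. Acosta and Klein \cite{AK} proved analyticity of the density of states for laws close to a Cauchy law, and Dolai and Krishna \cite{DK} proved smoothness for smooth laws at high disorder. Klein's theorem on extended states \cite{Klein} allows singular laws, but concerns weak disorder and energies inside the free band. The finer results on the phase diagram \cite{AW,AL} assume that $V$ has a density. They include the absence of edge localization at weak bounded disorder \cite{AW}, so Theorem~\ref{T:loc} needs some hypothesis like \eqref{cond}. Edge localization for Bernoulli potentials was proved in Euclidean settings in \cite{BK,DS,LZ}, by multiscale arguments that use polynomial volume growth. We know of no earlier proof, on the Bethe lattice, of absolute continuity of $\Nc$ at general disorder or of localization for a Bernoulli potential. (We have not checked this account against the most recent preprints on the model.)

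The second line concerns distributional fixed points. Fill and Janson \cite{FJ} showed that the fixed points of the {\tt Quicksort} recursion are the convolutions of one law with the Cauchy laws. They use the compatibility of Cauchy convolution with the recursion. They improve a characteristic function by successive substitutions, starting from an inequality of the form $M\le M^2+\cdots$. They finish by comparing solutions through a homogeneous equation. We take analogous steps with the recursion for the Green function, at high rather than low frequency. For this recursion, the passage to a real equation through Cauchy laws appears in Miller and Derrida \cite{MD}, and the transform and norms of Lemma~\ref{L:T} are those of the supersymmetric method \cite{CK,AK}. That method normally draws its decay from the characteristic function of $V$. Here we show that the unknown fixed point supplies the decay itself.

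Section~\ref{S:eq} sets up the fixed-point equation and shows that its solutions cannot develop atoms as $\Im z\to0$. Section~\ref{S:inf} shows that their characteristic functions tend to $0$ uniformly, then that they are bounded in $L^2$, and then that they are bounded in the Schwartz space. Section~\ref{S:main} treats the homogeneous equation and completes the proof of Theorem~\ref{T:main}. Section~\ref{S:loc} proves Theorem~\ref{T:loc}. Several steps use compactness, so the constants are not explicit.

\section{A fixed-point equation}\label{S:eq}

Let $\HH$ be the open upper half-plane and $\Rh=\RR\cup\{\infty\}$ the projective line. Fix an arbitrary $R>2\sqrt K$, and let $z=E+i\eta$ range over $\Zc:=\{z\in\HH:|z|\le R\}$. Constants $C,c>0$ may depend on $K$, $R$, and the law of $V$, but not on $z$.

Cut one edge of the tree, and let $\Gamma=\Gamma(z)$ be the diagonal resolvent entry of the resulting operator at an endpoint of that edge. Then $\Gamma\in\HH$ and $|\Gamma|\le1/\eta$. The Schur complement formula gives
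\begin{equation}\label{rec}
\Gamma\eqd-\frac1\Sigma,\qquad \Sigma:=z-V+\Gamma_1+\dots+\Gamma_K,
\end{equation}
and $G(o,o;z)\eqd-1/(\Sigma+\Gamma_{K+1})$. Here the $\Gamma_i$ are copies of $\Gamma$, independent of each other and of $V$. For $t\ge0$ put $e_w(t):=e^{itw}$ and
$$
\psi:=\EE\,e_\Gamma,\qquad b:=\EE\,e_{z-V},\qquad \chi:=\EE\,e_\Sigma=b\psi^K .
$$
Note that $|\chi|\le|\psi|^2\le1$ and $|b^{(j)}|\le\EE|z-V|^j$. Since $-1/w=i\int_0^\infty e_w$,
\begin{equation}\label{EG}
\EE\,G(o,o;z)=i\int_0^\infty b\,\psi^{K+1}\,dt .
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(0,\infty)$, let $\Sc$ be the Schwartz space of $[0,\infty)$, and put
$$
\|f\|_n^2:=\sum_{m=0}^n\sum_{j=0}^{m+1}\|t^{m/2}f^{(j)}\|^2 .
$$
Thus $\|\cdot\|_0$ is the norm of the Sobolev space $H^1$. Hardy's inequality $\|t^{m/2}f\|\le2\|t^{1+m/2}f'\|$ shows that these norms generate the topology of $\Sc$. Integrating the derivative of $t^m|f^{(j)}|^2$ from $t$ to $\infty$ gives
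\begin{equation}\label{sup}
t^m|f^{(j)}(t)|^2\le2\|t^{m/2}f^{(j)}\|\,\|t^{m/2}f^{(j+1)}\|\le\|f\|_m^2,\qquad j\le m.
\end{equation}

\begin{lemma}\label{L:T}
The linear map $T:e_w\mapsto e_{-1/w}$, $w\in\HH$, extends to a continuous involution of $H^1$ and of $\Sc$. It satisfies $Tf(0)=f(0)$ and
\begin{equation}\label{iso}
\|t^{m/2}(Tf)^{(j)}\|=\|t^{m/2}f^{(m+1-j)}\|,\qquad0\le j\le m+1,
\end{equation}
for $f\in\Sc$, and also for $f\in H^1$ when $m=0$. If $f(0)=0$, then
\begin{equation}\label{iso0}
\|t^{-1/2}Tf\|=\|t^{-1/2}f\|,\qquad\int_0^\infty(Tf)\,e_w=w^{-2}\int_0^\infty f\,e_{-1/w}.
\end{equation}
We have $\psi,\chi\in H^1$ and
\begin{equation}\label{fix}
\psi=T\chi=T(b\psi^K).
\end{equation}
If all moments of $V$ are finite, then $z\mapsto\psi$ is holomorphic from $\HH$ into $\Sc$.
\end{lemma}

\begin{proof}
Write $e_w=e^{-at}$ with $\Re a>0$, so that $T$ replaces $a$ by $1/a$. For the pair $e^{-at}$, $e^{-\bar ct}$, the inner products belonging to the two sides of \eqref{iso} both equal $m!\,(ac)^{m+1-j}(a+c)^{-m-1}$. The exponentials span a dense subspace of $H^1$ and of $\Sc$, by uniqueness for the Laplace transform, so $T$ extends. Next,
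$$
\int_0^\infty(e^{-at}-e^{-t})(e^{-ct}-e^{-t})\,\frac{dt}t=\log\frac{(1+a)(1+c)}{2(a+c)}
$$
is unchanged when $a,c$ are replaced by their reciprocals. For $f=e_p-e_q$, both sides of the second identity in \eqref{iso0} equal $i(q-p)/[(pw-1)(qw-1)]$. So \eqref{iso0} follows by density.

Finally, $\Im\Sigma\ge\eta$, so $\|e_\Sigma\|_n=O((1+|V|)^{n+1})$ locally uniformly in $z\in\HH$. We may therefore take expectations in $Te_\Sigma=e_{-1/\Sigma}$, and holomorphy is preserved.
\end{proof}

Equation \eqref{fix} has a real form. Let $\zeta$ be an independent standard Cauchy variable, and call $\Re w+\zeta\Im w$ the {\em projection\/} of $w\in\HH$. Its characteristic function on $t\ge0$ is $e_w$, and its law is the harmonic measure of $\HH$ seen from $w$. Hence projection commutes, in law, with independent sums and with $w\mapsto-1/w$. Let $X$ be the projection of $\Gamma$, and let $\mu_z$ be its law. Then $X$ has characteristic function $\psi$ on $t\ge0$, and
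\begin{equation}\label{real}
X\eqd-\frac1S,\qquad S:=E+\eta\zeta-V+X_1+\dots+X_K,
\end{equation}
with independent summands. We write $Y:=S-X_1$.

Call a sequence $(z_l)$ in $\Zc$ {\em convergent\/} if $z_l$ converges and $\mu_{z_l}$ converges weakly on $\Rh$. Every sequence has a convergent subsequence. To study the limits we need a standard observation (cf.~\cite{Furst}).

\begin{lemma}\label{L:max}
Let $W$ be a nonconstant complex random variable. A law on the Riemann sphere that is stationary for the random map $x\mapsto-1/(x+W)$ has no atoms.
\end{lemma}

\begin{proof}
Otherwise let $F$ be the finite set of atoms of largest mass. Stationarity forces $-1/F=F+W$ almost surely. So $F$ is invariant under a nonzero translation, and $F=\{\infty\}$. But then $-1/F=\{0\}\ne F+W$.
\end{proof}

The lemma does not apply directly to limits of \eqref{real}, because mass might escape to $\infty$, and two infinite summands might cancel. A counting argument deals with both possibilities.

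\begin{proposition}\label{P:atoms}
Along a convergent sequence, the limit $\mu$ of $\mu_{z_l}$ has no atoms in $\Rh$.
\end{proposition}

\begin{proof}
Put $Y_i:=S-X_i$. Along a subsequence, $(V,S,(X_i),(Y_i))$ converges in law in $\RR\times\Rh^{2K+1}$. We keep the same letters for the limit, which has the following properties.
\begin{itemize}
\item The $X_i$ and $-1/S$ have law $\mu$, and the joint law is symmetric in the indices.
\item $X_i$ is independent of $(Y_i,(X_j)_{j\ne i})$, and $V$ is independent of $(S+V,(X_i),(Y_i+V))$.
\item $S=X_i+Y_i$ unless both terms are infinite, and $S$ is finite if all $X_i$ are finite.
\end{itemize}
Suppose that the set $\Ac$ of atoms of $\mu$ is nonempty, and put
$$
q:=\mu\{\infty\},\quad\alpha:=\mu\{0\},\quad s:=\mu(\Ac\cap\RR),\quad y:=\PP(Y_1\ne\infty;\ X_2,\dots,X_K\in\Ac).
$$

We first show that $Ky>1$. Let $\Ec$ be the event that $S\ne\infty$ and all $X_i$ lie in $\Ac$. For each real $x$, the event $\{S=x,\ X_i\notin\Ac\}$ is null by independence. Now $\PP(S=0)=q$, and the atoms of $S$ in $\RR\setminus\{0\}$ have total mass $s-\alpha$. Hence
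\begin{equation}\label{count1}
\PP(\Ec)-q=\PP(\Ec,\,S\ne0)\ge s-\alpha .
\end{equation}
Let $I$ be the number of infinite $X_i$. The event $\{S=\infty\}$ has probability $\alpha$, is disjoint from $\Ec$, and forces $I\ge1$. Hence
\begin{equation}\label{count2}
\alpha+\EE[I;\Ec]\le\EE I=Kq .
\end{equation}
If $\PP(\Ec)$ were $0$, these two relations would give $q=\alpha=s=0$. So $\PP(\Ec)>0$. Since $V$ is nonconstant and independent of $({\bf1}_\Ec,S+V)$, it follows that $\PP(\Ec,S\ne0)>0$. Also $\PP(\Ec,X_1\ne\infty)=sy$. Therefore, by \eqref{count1}--\eqref{count2},
$$
Ksy=\EE[K-I;\Ec]\ge K(\PP(\Ec)-q)+\alpha>\PP(\Ec)-q+\alpha\ge s,
$$
and $Ky>1$.

Now choose a finite set $F\subset\Ac$ such that
$$
\kappa:=K\,\PP(Y_1\ne\infty;\ X_2,\dots,X_K\in F)>1.
$$
Let $W$ have the law of $Y_1$ conditioned on this event. Under the conditioning, $V$ keeps its law and remains independent of $Y_1+V$, so $W$ is nonconstant. Let $\Pi$ be the transition kernel of the Markov chain $x\mapsto-1/(x+W)$ on $\Rh$. Then
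$$
\mu\ge(\kappa/K)\,\mu\Pi,\qquad\mu\ge\kappa\,(\mu|_{F^c})\Pi .
$$
The second inequality holds because the $K$ events $\{X_i\notin F,\ Y_i\ne\infty,\ X_j\in F\text{ for }j\ne i\}$ are disjoint. By iterating it, we see that the chain started from $\mu$ avoids $F$ for $n$ steps with probability $O(\kappa^{-n})$. By the first inequality, the return time to $F$ from each point of $F$ then has finite mean.

So the Ces\`aro averages of the laws of the chain started in $F$ give $F$ a mass bounded away from $0$. The kernel $\Pi$ is Feller and $\Rh$ is compact, so a limit point of these averages is stationary. It charges the finite set $F$, contrary to Lemma~\ref{L:max}.
\end{proof}

By compactness, the $\mu_z$-mass of an arc of $\Rh$ tends to $0$ with its length, uniformly in the arc and in $z\in\Zc$. We call this {\em uniform nonatomicity}. In particular the $\mu_z$ are tight on $\RR$, and the functions $\psi$ are uniformly equicontinuous.

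\section{Behavior of $\psi$ near $\infty$}\label{S:inf}

Each result of this section is obtained by feeding the preceding one back into the fixed-point equation. The first gain is a logarithmic moment.

\begin{lemma}\label{L:log}
Along a convergent sequence, the variables $\log^+|X|$ are uniformly integrable.
\end{lemma}

\begin{proof}
Put $J(a):=\int_a^\infty|\psi|^2\,dt/t$, which is finite since $\psi\in L^2$. Esseen's concentration inequality gives
$$
\PP(|X|>r)=\PP(|S|<1/r)\le\frac Cr\int_0^r|\chi|\le\frac Cr\int_0^r|\psi|^2 .
$$
Integrating against $dr/r$, we obtain
\begin{equation}\label{tail}
\EE\log^+(|X|/r)\le C\,(a/r+J(a)),\qquad a,r>0.
\end{equation}

The average of $|\psi|^2$ over an interval of length $L$ is at most $\EE\min(1,2/(L|X_1-X_2|))$. By uniform nonatomicity we can fix $L\ge1$ so that this is less than $1/4$. On each such interval $I$, either $|\psi|\le3/4$ throughout, or, by equicontinuity, $|\psi|\in[1/2,3/4]$ on a subinterval of length at least $c$. In both cases $\int_I(|\psi|^2-|\psi|^4)\ge c\int_I|\psi|^2$.

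Now put $u:=\psi-e^{-t}$, $w:=\chi-e^{-t}$, and $D:=(|u|^2-|w|^2)/t$. Since $u=Tw$, \eqref{iso0} gives $\int_0^\infty D=0$. Summing the last estimate over consecutive intervals gives
\begin{equation}\label{high}
\int_a^\infty D\ge c\,J(a)-4e^{-a},\qquad a\ge L.
\end{equation}
On $(0,1)$ we have $|u|+|w|\le C(t+|1-\psi|)$. Moreover $|1-\psi(t)|\le\EE\min(2,t|X|)$, so \eqref{tail} yields $\int_0^1|1-\psi|\,dt/t\le C(1+J(L))$. By equicontinuity, then,
\begin{equation}\label{low}
\int_0^\delta(|u|^2+|w|^2)\,\frac{dt}t\le\omega(\delta)\,(1+J(L)),
\end{equation}
where $\omega$ does not depend on $z$ and $\omega(0+)=0$. From $\int D=0$ we get
$$
c\,J(L)\le\omega(\delta)(1+J(L))+4\log(L/\delta)+4.
$$
Taking $\delta$ small shows that $J(L)\le C$.

Thus $u_l$ and $w_l$ are bounded in $L^2(dt/t)$ along the sequence, and converge weakly there to their pointwise limits. Since $T$ extends to a linear isometry of that space, the two limits have equal norms. So the limit $D_\infty$ of $D_l$ is integrable, with integral $0$. By \eqref{low} and bounded convergence, $\int_0^aD_l\to\int_0^aD_\infty$, and hence $\int_a^\infty D_l\to\int_a^\infty D_\infty$. Now \eqref{high} gives $\lim_{a\to\infty}\limsup_lJ_l(a)=0$, and \eqref{tail} finishes the proof.
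\end{proof}

From now on $Y_1,Y_2,\dots$ denote independent copies of $Y$. Let $SL_2(\RR)$ act by M\"obius maps, and let $A_j:=\left(\begin{smallmatrix}0&-1\\1&Y_j\end{smallmatrix}\right)$, which acts as $x\mapsto-1/(x+Y_j)$. By \eqref{real} and optional stopping for the bounded martingales $\int f(A_1\cdots A_nx)\,\mu_z(dx)$,
\begin{equation}\label{stop}
X\eqd A_1\cdots A_\tau X'
\end{equation}
for every almost surely finite stopping time $\tau$. Here $X'\sim\mu_z$ is independent of the $A_j$.

We use Furstenberg's theorem in the following form; see \cite{Furst} and \cite[Part~A, Chapters II--III]{BL}. {\em If the $Y_j$ are i.i.d., real and nonconstant, with $\EE\log^+|Y_1|<\infty$, then $n^{-1}\EE\log|vA_1\cdots A_n|$ converges to a positive constant, uniformly over unit row vectors $v$.}

\begin{lemma}\label{L:over}
Along a convergent sequence, for all large $l$, all row vectors $v\ne0$, and all $r>|v|$, there are almost surely finite stopping times $\tau$ such that the ratios $|vA_1\cdots A_\tau|/r$ are at least $1$ and form a tight family.
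\end{lemma}

\begin{proof}
Apply Furstenberg's theorem to the limit law of $Y$. By Lemma~\ref{L:log}, there is then an $N$ such that $\EE\log|vA_1\cdots A_N|\ge1$ for all unit $v$ and all large $l$.

Put $x_n:=\log(|vA_1\cdots A_{nN}|/r)$. The increment $x_{n+1}-x_n$ has conditional mean at least $1$. Its modulus is at most $\xi_{n+1}$, the sum of $\log\|A_j\|$ over the next block of $N$ indices. The $\xi_n$ are i.i.d.\ copies of a variable $\xi$ that is uniformly integrable in $l$. Fix $B>0$ with $\EE(\xi-B)^+\le1/2$, and let $n_*$ be the first $n$ with $x_n\ge0$.

Before time $n_*$, the process $\min(x_n,B)$ has drift at least $1/2$, so $\EE n_*<\infty$. For $a>0$, the process $\max(-a,\min(x_n,B))$ has nonnegative drift before $n_*$, and drift at least $1/2$ when $-a\le x_n<0$. Hence
$$
U(a):=\EE\,\#\{n<n_*:x_n\ge-a\}\le2(a+B).
$$
It follows that
$$
\PP(x_{n_*}>a)\le\sum_n\PP(n<n_*,\ x_n>a-\xi_{n+1})\le\EE[U(\xi-a);\xi>a]\le2\,\EE[\xi+B;\xi>a],
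$$
which tends to $0$ uniformly as $a\to\infty$. Take $\tau:=Nn_*$.
\end{proof}

The next result is the central step. For a single stationary measure on $\Rh$, with a moment assumption, Fourier decay was proved by Li \cite{Li} using stopping times and renewal theory. We need uniformity in $z$, and we obtain it from the branching.

\begin{proposition}\label{P:decay}
We have $\psi(t)\to0$ as $t\to\infty$, uniformly in $z\in\Zc$.
\end{proposition}

\begin{proof}
Fix a convergent sequence. For $g\in SL_2(\RR)$ with bottom row $v$, put $\phi_l(v):=|\EE\,e^{ig(X)}|$. This is well defined, because $v$ determines the function $g$ up to an additive constant. Put
$$
M:=\lim_{\epsilon\to0}\ \limsup_l\sup_{0<|v|\le\epsilon}\phi_l(v).
$$
The map $x\mapsto tx$ has bottom row $(0,t^{-1/2})$. So it suffices to prove that $M=0$, and we do so by showing that $M<1$ and $M\le M^2$.

By \eqref{stop}, $\phi_l(v)\le\EE\,\phi_l(vA_1\cdots A_\tau)$. By Lemma~\ref{L:over} with $r=1$, there is an $a$ such that, for $|v|<1$, the stopped vector has norm in $[1,a]$ with probability at least $1/2$. The limit law $\mu$ has no atoms, and $e^{ig(x)}$ is continuous in $(g,x)$ away from the pole. So on the annulus $1\le|v|\le a$, $\phi_l$ converges uniformly to the continuous function $|\int e^{ig}d\mu|$, which is less than $1$. Hence $M<1$.

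Pass to a subsequence with $\epsilon:=|v_l|\to0$ and $\phi_l(v_l)\to M$. By \eqref{real}, $\phi_l(v_l)=|\EE\,e^{ig(S)}|$ for some $g$ whose bottom row $(c,d)$ also has norm $\epsilon$. Represent the summands $X_1$ and $X_2$ of $S$, independently, in the form \eqref{stop}, using Lemma~\ref{L:over} with $v=(0,1)$ and $r=\epsilon^{-3/4}$. A matrix with bottom row $v'$ acts as $x\mapsto\beta+|v'|^{-2}k(x)$, with $\beta\in\RR$ and $k\in SO(2)$. Thus
$$
S=S_0+\sigma_1k_1(X_1')+\sigma_2k_2(X_2'),
$$
where $X_1',X_2'\sim\mu_{z_l}$ are independent of each other and of $\mathcal G:=(S_0,\sigma_1,\sigma_2,k_1,k_2)$. The variables $\log(\sigma_i/\epsilon^{3/2})$ are tight.

By uniform nonatomicity, the $k_i(X_i')$ are tight, and so is $\log(|cS+d|/\epsilon)$. Hence $S-S_0=O(\epsilon^{3/2})$ in probability, and $\log(|cS_0+d|/\epsilon)$ is tight too. Therefore
$$
g(S)-g(S_0)-\frac{S-S_0}{(cS_0+d)^2}=-\frac{c\,(S-S_0)^2}{(cS_0+d)^2(cS+d)}=O(\epsilon)
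$$
in probability. Conditioning on $\mathcal G$ gives
$$
\phi_l(v_l)\le\EE\prod_{j=1}^2\left|\EE\big[e^{i\lambda_jk_j(X_j')}\,\big|\,\mathcal G\big]\right|+o(1),\qquad\lambda_j:=\frac{\sigma_j}{(cS_0+d)^2}.
$$
The M\"obius map $\lambda_jk_j$ has a bottom row of norm $\lambda_j^{-1/2}$, which is $O(\epsilon^{1/4})$ in probability. So $M\le M^2$.
\end{proof}

This decay comes with no rate, but substitution into \eqref{fix} supplies one.

\begin{lemma}\label{L:L2}
We have $\sup_{z\in\Zc}\|\psi\|_0<\infty$.
\end{lemma}

\begin{proof}
By \eqref{iso}, $\|\psi'\|=\|\chi\|\le\|\psi^2\|$, and
$$
\|\psi\|=\|\chi'\|\le C\|\psi^2\|+K\|\psi'\|\le C\|\psi^2\|.
$$
By Proposition~\ref{P:decay}, $\|\psi^2\|\le\delta\|\psi\|+C_\delta$ for every $\delta>0$. Since $\|\psi\|$ is finite, taking $\delta$ small proves the lemma.
\end{proof}

\begin{corollary}\label{C:schw}
If all moments of $V$ are finite, then $\psi$ is bounded in $\Sc$, uniformly in $z\in\Zc$.
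\end{corollary}

\begin{proof}
We first bound $\|\psi\|_1$. Put $a_j:=\|t^{1/2}\psi^{(j)}\|$ and $a:=\|t^{1/2}\psi^2\|$. Then $a_2\le a$ by \eqref{iso}, and $a_1^2\le a_0a_2+\frac12$ by integration by parts. We have $|\chi''|\le C(|\psi|^2+|\psi'|+|\psi''|+|\psi'|^2)$. So \eqref{iso}, \eqref{sup}, and Lemma~\ref{L:L2} give
$$
a_0=\|t^{1/2}\chi''\|\le C\big(a+a_1+a_2+\sqrt{a_1a_2}\,\|\psi'\|\big)\le C\big(1+a+\sqrt{a_0a}\,\big).
$$
Hence $a_0\le C(1+a)$. Since $a\le\delta a_0+C_\delta$, all the $a_j$ are bounded.

Now let $n\ge2$, and suppose that $\|\psi\|_{n-1}\le C$. By \eqref{sup}, $|\psi|\le Ct^{-1/2}$, and $|\psi^{(j)}|\le Ct^{-j/2}$ for $j\le n-1$. In particular
\begin{equation}\label{top}
\|t^{n/2}\psi^{(n+1)}\|=\|t^{n/2}\chi\|\le C\|t^{(n-1)/2}\psi\|\le C .
\end{equation}
By \eqref{iso} and Leibniz's rule, it suffices to bound $\|t^{n/2}\psi^{(j_1)}\cdots\psi^{(j_K)}\|$ when $j_1\ge\dots\ge j_K$ and $\sum j_i\le n+1$. If $j_1=n+1$, use \eqref{top}. Otherwise put $r:=\max(1,j_2+\dots+j_K)$. Since $j_2\le n-1$, the product of the last $K-1$ factors is $O(t^{-r/2})$. Since $r\le n$ and $j_1\le n-r+1$, we have $\|t^{(n-r)/2}\psi^{(j_1)}\|\le\|\psi\|_{n-1}$.
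\end{proof}

\section{Proof of the main theorem}\label{S:main}

\subsection{The homogeneous equation}

Assume that all moments of $V$ are finite, and put $\theta_z:=b\psi^{K-1}$. The $z$-derivatives of $\psi$ satisfy linear equations whose homogeneous part is $u=KT(\theta_zu)$. We show that this equation acquires no nonzero solution as $\eta\to0$.

\begin{proposition}\label{P:hom}
Suppose that $z_l\to E\in\RR$ and $\theta_{z_l}\to\theta$ in $\Sc$. If $u\in\Sc$ satisfies $u(0)=0$ and $u=KT(\theta u)$, then $u=0$.
\end{proposition}

\begin{proof}
Given $\Gamma$, the event $|X|\ge|\Gamma|$ has probability $1/2$. So the $\Gamma(z_l)$ are tight, and we may assume that they converge in law to some $\Gamma\in\Hb$. This limit satisfies \eqref{rec} with $z=E$, and $\theta=\EE\,e_W$ with $W:=\Sigma-\Gamma_1$. The probability $p$ that $\Gamma$ is real satisfies $p=p^K$, so it is $0$ or $1$.

Suppose that $u\ne0$. The functions $h(w):=\int u\,e_w$ and $F(w):=\int(Tu)\,e_w$ are bounded and continuous on $\Hb$, holomorphic in $\HH$, and not identically zero. From $Tu=K\theta u$ and \eqref{iso0},
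\begin{equation}\label{Fh}
F(w)=K\,\EE\,h(w+W),\qquad h(w)=w^{-2}F(-1/w).
\end{equation}
In particular both functions are $O(|w|^{-2})$. Letting $w\to i\infty$ in $w^2h(w)$ and in $w^2F(w)$ gives $F(0)=-u'(0)$ and $h(0)=-K(\theta u)'(0)$. Thus $h(0)=KF(0)$.

\smallskip
{\em Case 1: $\Gamma\in\HH$ almost surely.} By Lemma~\ref{L:max}, $\Gamma$ has no atoms, so $F(\Gamma)\ne0$ almost surely. By \eqref{Fh} and symmetry,
$$
\EE\big[|F(\Gamma_1)|\Im\Gamma_1\big]\le K\,\EE\big[|h(\Sigma)|\Im\Gamma_1\big]=\EE\big[|h(\Sigma)|\Im\Sigma\big]=\EE\big[|F(\Gamma)|\Im\Gamma\big]<\infty .
$$
So equality holds in the triangle inequality, and $h(\Sigma)$ has almost surely the same argument as $F(\Gamma_1)$. The same is true of $F(\Gamma_2)$, so by independence the argument of $F(\Gamma)$ is constant. Now $h(\Sigma)=\Sigma^{-2}F(-1/\Sigma)$ forces $\Sigma^2>0$, which is impossible for $\Sigma\in\HH$.

\smallskip
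In the remaining cases $\Gamma$ is real. By Corollary~\ref{C:schw}, $\Gamma$ and $\Sigma$ then have continuous densities $\rho$ and $\tilde\rho$, with $\rho(x)=x^{-2}\tilde\rho(-1/x)$.

\smallskip
{\em Case 2: $\tilde\rho(0)>0$.} Then $\rho(x)>0$ for large $|x|$. Hence $\rho*\rho$ and $\tilde\rho$ are positive everywhere, so $\rho>0$ off $0$, and $W$ has support $\RR$.

Let $\nu_l$ be the law of $\Gamma(z_l)$, weighted by $\Im w/(1+|w|^2)$ and normalized. We may assume that $\nu_l\to\nu$ weakly on the compact space $\Hb\cup\{\infty\}$. For continuous $f\ge0$ on this space, put
$$
\Pc f(w):=K\,\EE\left[f\Big(\frac{-1}{w+W}\Big)\frac{1+|w|^2}{1+|w+W|^2}\right],\qquad\Pc f(\infty):=Kf(0),
$$
and define $\Pc_l$ in the same way at $z_l$. The weight is invariant under $w\mapsto-1/w$, and $\Im\Sigma\ge\sum_i\Im\Gamma_i$. So $\int\Pc_lf\,d\nu_l\le\int f\,d\nu_l$. The integrand in $\Pc f$ is nonnegative and jointly continuous in $(w,W)$, so in the limit
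$$
\int\Pc f\,d\nu\le\int f\,d\nu .
$$
Taking $f=1$ shows that $\nu\{\infty\}\le1/K$.

Now take $f(w):=(1+|w|^2)|F(w)|$, with $f(\infty)=|h(0)|=Kf(0)$. For finite $w$, \eqref{Fh} gives $\Pc f(w)=K(1+|w|^2)\,\EE|h(w+W)|\ge f(w)$. So $\Pc f=f$ holds $\nu$-almost everywhere, and in particular at some finite $w$. For this $w$, the values $h(w+x)$, $x\in\RR$, lie on a single closed ray from $0$. Their integral over $x$ vanishes by Cauchy's theorem, so they all vanish. Thus $ue_w$ has zero Fourier transform, a contradiction.

\smallskip
{\em Case 3: $\tilde\rho(0)=0$.} Put $O:=\{\rho>0\}$ and $\tilde O:=\{\tilde\rho>0\}$. Then $0\notin\tilde O$, $-1/\tilde O\subset O$, and almost surely $E-V+O+\dots+O\subset\tilde O$, with $K$ summands. So $O$ cannot contain half-lines in both directions. Nor can $O$ equal $(a,\infty)$, since then $\Sigma>0$ and hence $\Gamma<0$ almost surely. Similarly $O\ne(-\infty,a)$. Therefore $O$ has a bounded component $J$.

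We need a substitute for the imaginary part. If $x$ lies in the component $(a,a')$ of an open set $U\subsetneq\RR$, put
$$
\delta_U(x):=\Big(\frac1{x-a}+\frac1{a'-x}\Big)^{-1}.
$$
This increases with $U$, and $\delta_{-1/U}(-1/x)=\delta_U(x)/x^2$ if $0\notin U$. The harmonic mean is superadditive, so $\delta_{\tilde O}(\Sigma)\ge\sum_i\delta_O(\Gamma_i)$. Since $\delta_J$ is strictly concave, this inequality is strict when the $\Gamma_i$ are distinct points of $J$, which happens with positive probability. Also $h\ne0$ almost everywhere on $\RR$, because $h$ is bounded and holomorphic in $\HH$. Hence
$$
\EE\big[|F(\Gamma_1)|\delta_O(\Gamma_1)\big]\le\EE\Big[|h(\Sigma)|\sum_i\delta_O(\Gamma_i)\Big]<\EE\big[|h(\Sigma)|\delta_{\tilde O}(\Sigma)\big]\le\EE\big[|F(\Gamma)|\delta_O(\Gamma)\big].
$$
These expectations are finite, since $\delta_O(x)=O(1+|x|)$, and the first equals the last. This is again a contradiction.
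\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(a) By \eqref{EG} and Lemma~\ref{L:L2}, $|\EE\,G(o,o;z)|\le\|\psi\|^2\le C$ on $\Zc$. By Stieltjes inversion, $\Nc$ has a bounded density on $(-R,R)$, and $R$ is arbitrary.

(b) We show by induction on $k$ that $\partial_z^k\psi$ is bounded in $\Sc$ for $z\in\Zc$. The case $k=0$ is Corollary~\ref{C:schw}. For $k\ge1$, put $u:=\partial_z^k\psi$. Differentiating \eqref{fix} and using $\partial_zb=itb$, we get
$$
u=KT(\theta_zu)+v,\qquad u(0)=0,
$$
where $v$ is bounded in $\Sc$ by the induction hypothesis. The functions $\theta_z$ are also bounded in $\Sc$. So for $n\ge1$, \eqref{iso} and Leibniz's rule give
$$
\|t^{n/2}u^{(n+1)}\|\le C_n\|u\|_0+\|v\|_n,\qquad\|\theta_zu\|_n\le C_n\big(\|u\|_{n-1}+\|t^{n/2}u^{(n+1)}\|\big).
$$
Since $T$ preserves $\|\cdot\|_n$, it follows that $\|u\|_n\le C_n(\|u\|_0+1)$ for every $n$.

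Suppose that $\|u\|_0\to\infty$ along a sequence $z_l$. Bounded subsets of $\Sc$ are relatively compact, so along a subsequence $z_l$, $\theta_{z_l}$, and $u/\|u\|_0$ all converge. The limit of $z_l$ is real, because $\psi$ is holomorphic in $\HH$. The limit of $u/\|u\|_0$ is then a nonzero solution of the homogeneous equation, contrary to Proposition~\ref{P:hom}. This completes the induction.

By \eqref{EG}, every derivative of $\EE\,G(o,o;z)$ is bounded on $\Zc$. So this function extends smoothly to the real axis, and the density $\pi^{-1}\Im\EE\,G(o,o;E+i0)$ of $\Nc$ is $C^\infty$.
\end{proof}

\section{Proof of localization}\label{S:loc}

We follow the fractional moment method \cite{AM} in the form given by Graf \cite{Graf}. The difference is that we average over a side branch of the tree instead of a value of the potential.

By Section~\ref{S:main}, $z\mapsto\psi$ extends continuously to $\overline\Zc$, with values in $\Sc$. So the laws of $X$ and $Y$ extend weakly continuously to $\overline\Zc$, and their densities are uniformly bounded. Hence for $0<s<1$,
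\begin{equation}\label{frac}
\EE|Y+\beta|^{-s}\le C_s\qquad\text{for all }\beta\in\RR.
\end{equation}
Let $D_n(y_1,\dots,y_n)$ be the determinant of the tridiagonal matrix with diagonal entries $y_j$ and off-diagonal entries $1$. Put $\Delta_n(z):=\EE|D_n(Y_1,\dots,Y_n)|^{-s}$, with $\Delta_0=1$.

\begin{lemma}\label{L:edge}
Under the hypotheses of Theorem~\ref{T:loc}, there are $s\in(0,1)$ and $c>0$ such that $\Delta_n(z)\le CK^{-n}e^{-2cn}$ for all $n$ and all $z\in\Zc$ near $E_0$.
\end{lemma}

\begin{proof}
For real $z<E_0$, comparison with the operator without potential gives $0<\Gamma(z)\le K^{-1/2}$. By continuity, $X\in[0,K^{-1/2}]$ at $z=E_0$. So at $E_0$ we have $-Y_j\ge V_j+K^{1/2}+K^{-1/2}$, where the $V_j$ are independent copies of $V$. The ratios $r_j:=-D_j/D_{j-1}$ satisfy $r_1=-Y_1$ and $r_j=-Y_j-1/r_{j-1}$. By induction $r_j\ge V_j+\sqrt K$, and so
$$
\Delta_n(E_0)\le\big(\EE(V+\sqrt K)^{-s}\big)^n.
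$$
By \eqref{cond}, we can choose $s$ near $1$, and then $N$, so that $C_s\Delta_N(E_0)<\frac12K^{-N-1}$.

The determinant $D_{n+m+1}$ is affine in $y_{n+1}$, and the coefficient is the product of the determinants on either side. So \eqref{frac} gives
\begin{equation}\label{sub}
\Delta_{n+m+1}\le C_s\Delta_n\Delta_m .
\end{equation}
The same inequality with an exponent in $(s,1)$ shows that $|D_N|^{-s}$ is uniformly integrable. Hence $\Delta_N$ is continuous at $E_0$, and $C_s\Delta_N(z)\le\frac12K^{-N-1}$ nearby. Now iterate \eqref{sub} with $m=N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:loc}]
Let $o=x_1,\dots,x_n,x$ be the path from $o$ to a vertex $x$ at distance $n\ge1$. Let $y_j$ be $z-V_{x_j}$ plus the sum of the variables $\Gamma$ of the branches that leave this path at $x_j$. There are $K$ such branches for $j=1$ and $K-1$ for the other $j$. By the resolvent identity and Cramer's rule,
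$$
|G(o,x;z)|=a\,|G(x,x;z)|,\qquad a:=|D_n(y_1,\dots,y_n)|^{-1}.
$$
Together with the identity $\eta\sum_y|G(y,x;z)|^2=\Im G(x,x;z)$, this gives
$$
\eta|G(o,x;z)|^2\le\min(1,a^2)\Im G(x,x;z)\le a^s\Im G(x,x;z).
$$
Write $G(x,x;z)=-1/(w+\Gamma')$, where $\Gamma'$ comes from one branch beyond $x$ and is independent of $(a,w)$. The conditional mean of $\Im G(x,x;z)$ given $(a,w)$ is $\Re\int e_w\psi\le C$. Thus $\eta\,\EE|G(o,x;z)|^2\le C\,\EE a^s$.

As a function of $y_j$, the determinant $D_n$ is a multiple of $y_j+\beta$, and $\Im\beta\ge0$ when the other entries lie in $\Hb$. The function $\log|y_j+\beta|$ is the Poisson integral of its boundary values. By Jensen's inequality, replacing the $y_j$ one at a time by their projections can only increase $\EE a^s$. Applying \eqref{frac} to the first entry then gives $\EE a^s\le C_s\Delta_{n-1}$. So by Lemma~\ref{L:edge} there is an interval $I=[E_0,E_0+\epsilon]$ such that, for small $\eta$,
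\begin{equation}\label{Q}
\EE\,Q_\eta(x)\le CK^{-n}e^{-2cn},\qquad Q_\eta(x):=\frac\eta\pi\int_I|G(o,x;E+i\eta)|^2\,dE\le1 .
\end{equation}

Since $\Nc$ has no atoms, the endpoints of $I$ are almost surely not eigenvalues. Let $P_\lambda$ be the projection onto $\ker(H-\lambda)$. By Wiener's theorem, $Q_\eta(x)\to Q_0(x):=\sum_{\lambda\in I}|P_\lambda(o,x)|^2$ as $\eta\to0$. There are $(K+1)K^{n-1}$ vertices at distance $n$ from $o$, so \eqref{Q} justifies dominated convergence:
$$
\Nc(I)=\lim_{\eta\to0}\sum_x\EE\,Q_\eta(x)=\sum_x\EE\,Q_0(x)=\EE\sum_{\lambda\in I}P_\lambda(o,o).
$$
Thus the spectral measure of $\delta_o$ almost surely has no continuous part in $I$. The same holds at every vertex, so the spectrum in $I$ is pure point.

Finally, \eqref{Q} shows that $\sum_xe^{c\,{\rm dist}(o,x)}Q_0(x)$ is almost surely finite, and the same holds with $o$ replaced by any vertex $y$. So the eigenfunctions $P_\lambda\delta_y$, which span the spectral subspace of $I$, have the stated decay.
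\end{proof}

\end{document}
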